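\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\W}{W}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pr}{\mathbb P}
\renewcommand{\phi}{\varphi}
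\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\H}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\U}{\mathcal U}
\newcommand{\scO}{\mathcal O}
\newcommand{\scL}{\mathcal L}
\newcommand{\scN}{\mathcal N}
\newcommand{\scG}{\mathcal G}
\newcommand{\scP}{\mathcal P}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fT}{\mathfrak T}

\title{Projective moduli spaces of Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct projective moduli spaces of Fano fibrations over a fixed smooth projective base of any dimension. Only the general fibre is required to be K-semistable, and the fibrations need not be flat.

Dervan and Sektnan conjectured that such spaces exist. We show that the conjecture fails for their notion of stability, because a family of stable fibrations can have no semistable limit, and we prove it for a Gieseker-type version of that notion. For families of K-semistable Fano varieties, the new condition lies between their stability and their semistability, as happens for vector bundles. The main step is to extend covariants of the K-moduli stack across the singular fibres of any normal fibration.
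\end{abstract}

\maketitle

\section{Introduction}

A cubic surface is given by a cubic form, and a family of cubic surfaces over a variety $B$ is given by a vector bundle of rank four carrying such a form. Geometric invariant theory (GIT) therefore classifies both the surfaces and their families. For general Fano varieties, the first half of this picture has been replaced by K-stability, which produces a projective moduli space \cite{ABHX,CP,XZ,LXZ}. The present paper is about the second half.

Dervan and Sektnan \cite{DS} introduced a stability condition for polarised fibrations $(X,H)\to(B,L)$, extending slope stability of bundles. They conjectured that polystable fibrations over a fixed base have a separated moduli space, and that for Fano fibrations this space is projective once singular and non-flat fibrations are admitted \cite[Conjecture 1.6 and the discussion following it]{DS}.

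Ortu has since built an analytic moduli space of submersions with an optimal symplectic connection \cite{Ortu}, and Hattori has constrained the singularities of semistable fibrations \cite{Hat1}. Over curves, spaces of maps to quotient stacks have been compactified by allowing the curve to degenerate or the target to be enlarged \cite{CKM,DLI}, and there are moduli spaces of Calabi--Yau fibrations \cite{HH,IZ}. We know of no earlier projective moduli space of general Fano fibrations over a fixed base. We prove three things.

\begin{enumerate}[(i)]
\item Fano fibrations satisfying a Gieseker-type stability condition have a projective moduli space, over a base of any dimension.
\item For families of K-semistable varieties, this condition is related to that of Dervan--Sektnan as Gieseker stability is related to slope stability.
\item Some change of the stability condition is necessary: read literally, the projectivity conjecture is false.
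\end{enumerate}

\subsection{Projective moduli}
Fix a union of components of the K-moduli stack, and an integer $r$ such that $-rK$ is very ample on each of its members, with fixed Hilbert polynomial. A \emph{Fano fibration} consists of a torsion-free sheaf $E$ on $B$ and a closed subscheme $X\subset\pr(E)$ whose generic fibre is one of these varieties, embedded by $|-rK|$. Nothing is assumed about the other fibres. We write $H=\scO_X(1)$ and $\pi:X\to B$.

The fibration is \emph{normal} if $X$ is a normal variety and $E=\pi_*H$. Any normal polarised variety over $B$ whose general fibre is an anticanonically polarised K-semistable Fano variety takes this form, after passing to a power of its polarisation. Fix the Hilbert polynomials of $E$ and $X$, and let $\fF$ be the closure of the stack of normal fibrations inside the stack of all Fano fibrations.

A filtration of $E$ is \emph{special} if it degenerates the generic fibre to a K-semistable Fano variety. \emph{Gieseker semistability} asks that Gieseker's inequality hold for special filtrations, with ties broken by the Hilbert weight of $X$; see Definition \ref{def:gieseker}.

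\begin{theorem}\label{main}
The Gieseker semistable fibrations form an open substack of $\fF$ which is of finite type and admits a projective good moduli space. The isomorphism classes of Gieseker stable fibrations are the points of an open subscheme of this space.
\end{theorem}

Thus a family of Gieseker semistable fibrations over a punctured curve has, after a finite base change, a semistable limit fibred over the same $B$. The limit is unique up to S-equivalence. A fibration with K-stable general fibre is always Gieseker stable, however singular its other fibres may be.

K-stability is not a GIT condition on the Hilbert scheme, so the theorem cannot be proved by linearising the natural parameter space. We use the \emph{covariants} of the K-moduli stack, that is, the natural tensors on $H^0(-rK)$ with values in powers of the CM line. They turn a fibration into a sheaf with a rational tensor, and sheaves with regular tensors have projective moduli by work of G\'omez--Sols \cite{GS} and Schmitt \cite{Sch}. The difficulty is that covariants have poles at the unstable fibres, and these fibres are arbitrary. Theorem \ref{extension} gives a single system of covariants which is regular on \emph{every} normal fibration.

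\subsection{Stability of fibrations}
Call a fibration a \emph{K-semistable family} if it is induced by a morphism from $B$ to the K-moduli stack. The words ``stable'' and ``semistable'', without qualification, refer to the notions of Dervan--Sektnan.

\begin{theorem}\label{compare}
Fix a Hilbert polynomial. There is a $k_0$ such that for all $k\geq k_0$, and all K-semistable families $(X,H)\to(B,L)$ with this Hilbert polynomial, the fibration $X\subset\pr(\pi_*H^k)$ satisfies
$$\text{stable}\Rightarrow\text{Gieseker stable}\Rightarrow\text{Gieseker semistable}\Rightarrow\text{semistable}.$$
\end{theorem}

So all stable K-semistable families with given Hilbert polynomial are stable points of one projective moduli space. In the course of the proof we show that stability and semistability of such families can be tested on special filtrations (Theorem \ref{special}). This is the stable and semistable form of \cite[Conjecture 1.5]{DS}.

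\subsection{Failure of semistable reduction}
The last implication in Theorem \ref{compare} cannot extend to the boundary of any compactification by Fano fibrations over $B$.

\begin{theorem}\label{failure}
There is a family of stable cubic surface fibrations over $\pr^1$, parametrised by $\C^*$, such that no flat limit over $\pr^1$ with anticanonically polarised K-semistable general fibre is semistable. This remains so after any base change of the parameter curve.
\end{theorem}

\subsection{Outlook}
Our spaces depend on $r$, as compactified moduli of principal bundles depend on a representation. It would be interesting to know how they vary with $r$, and to describe the boundary of $\fF$ intrinsically. We make no claim about polystability in the sense of \cite{DS}. Already for bundles, slope polystability does not imply Gieseker semistability.

\subsubsection*{Outline}
Section \ref{sec:notions} contains the definitions. Covariants are constructed and extended in Section \ref{sec:covariants}, and Theorem \ref{main} is proved in Section \ref{sec:moduli}. Theorems \ref{compare} and \ref{failure} are proved in Section \ref{sec:compare}.

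\subsection*{Notation}
The ground field is $\C$. The base $(B,L)$ is a smooth polarised variety of dimension $n\geq1$, and $\deg=c_1.L^{n-1}$. For a sheaf, $\pr(E)=\operatorname{Proj}\operatorname{Sym}E$. Inequalities $\succeq$ between polynomials in $j$ are meant for $j\gg0$, and between polynomials in $j,k$ for $k\gg j\gg0$.

\section{Fano fibrations and stability notions}\label{sec:notions}

\subsection{K-moduli}
Let our Fano varieties have dimension $m$ and volume $v=(-K)^m$, and write
$$h(k)=h^0(-krK)=a_0k^m+a_1k^{m-1}+\cdots,\qquad N=h(1),\qquad V=\C^N.$$
For a polynomial $p(k)=p_0k^{m+1}+p_1k^m+\cdots$, put $\theta(p)=p_0a_1/a_0-p_1$. Choose $\kappa>0$ and integers $\theta_1,\dots,\theta_{m+2}$ with $\sum\theta_kp(k)=\kappa\theta(p)$ for all such $p$. Whenever the complexes $R\pi_*H^k$ are perfect, set
\begin{equation}\label{eq:CM}
\lambda(X,H)=\bigotimes_{k=1}^{m+2}(\det R\pi_*H^k)^{\theta_k}.
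\end{equation}
For flat families this is a positive multiple of the CM line bundle. We use the K-moduli theorem in the following form; see \cite{Xu} for a full account.

\begin{theorem}[\cite{BX,ABHX,CP,XZ,LXZ}]\label{kmoduli}
Our K-semistable Fano varieties, embedded by $|-rK|$, are parametrised by a locally closed invariant subscheme $Z\subset\Hilb(\pr(V))$, and their moduli stack is $[Z/\PGL(V)]$. There is a good quotient $Z\to M$ with $M$ projective. For $\kappa$ sufficiently divisible, the linearised bundle $\lambda|_Z$ is the pullback of a very ample bundle $\scO_M(1)$.
\end{theorem}

Put $\M=[Z/\GL(V)]$. A \emph{family in $\M$} is a polarised family given by a morphism to $\M$. For such a family the higher direct images of $H^k$ vanish for $k\geq1$, and $R_k=\pi_*H^k$ is a vector bundle. Fix a basis $s_0,\dots,s_p$ of $H^0(M,\scO_M(1))$. We regard the $s_i$ as invariant sections of $\lambda$. The open sets $Z_i=\{s_i\neq0\}$ are affine and cover $Z$.

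\subsection{Fibration degenerations}
We recall the definitions of \cite[Sections 2.4 and 2.5]{DS}. Let $(X,H)\to B$ be a relatively polarised projective scheme of dimension $n+m$, with generic fibre in $\M$. A \emph{fibration degeneration} is a $\C^*$-equivariant relatively polarised scheme $(\X,\H)\to B\times\C$, flat over $\C$, whose fibre over $1$ is $X$ with a power of $H$. Pushing forward a large power of $\H$ recovers the description by sheaves given in \cite{DS}. In formulae we take the power of $H$ to be one.

Let $h(j,k)=\chi(X,k(jL+H))$, and let $w(j,k)$ be the corresponding total weight on $\X_0$. Our sign convention is $w(j,k)=\chi(\overline{\X},k(jL+\H))-h(j,k)$, where $\overline\X$ is the usual compactification over $\pr^1$. One expands
$$\DF(\X,jL+\H)=j^n\W_0+j^{n-1}\W_1+O(j^{n-2}).$$
The fibration is \emph{semistable} if always $\W_0\geq0$, and $\W_1\geq0$ when $\W_0=0$. It is \emph{stable} if, moreover, $\W_0=\W_1=0$ only when the minimum norm vanishes. This last condition says that the test configuration of a general fibre has trivial normalisation.

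Let $\rho_{k,w}$ and $d_{k,w}$ be the rank and degree of the part of weight $w$ of $\pi_*\H_0^k$. Put
$$\bar w_k=\frac1{h(k)}\sum_ww\rho_{k,w},\qquad \beta(k)=-\frac1{k^2h(k)}\sum_w(w-\bar w_k)d_{k,w}.$$
Riemann--Roch on $B$ gives
\begin{equation}\label{eq:expansion}
\frac{w(j,k)}{kh(j,k)}=\frac{\bar w_k}k-\frac{n}{L^n}\,\beta(k)\,j^{-1}+O(j^{-2}).
\end{equation}
The Donaldson--Futaki invariant is a negative multiple of the coefficient of $k^{-1}$ on the left. Hence $\W_0$ is a positive multiple of the Donaldson--Futaki invariant of a general fibre. If $\W_0=0$, then $\W_1$ is a positive multiple of the coefficient of $k^{-1}$ in $\beta(k)$. In that case $\W_1$ may be computed, up to a fixed positive factor, over a general complete intersection curve. It is also unchanged by twisting $\H$ with an equivariant line bundle from $B\times\C$.

\subsection{Gieseker stability}

\begin{definition}
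A \emph{family of Fano fibrations} over a scheme $S$ consists of an $S$-flat family $E$ of torsion-free sheaves of rank $N$ on $B$, and an $S$-flat closed subscheme $X\subset\pr(E)$. We require that $(X,E)$ define a morphism to $\M$ on an open set $U\subset B\times S$ meeting every fibre $B\times\{s\}$.
\end{definition}

We fix $P_E(j)=\chi(E\otimes L^j)$ and $h(j,k)$, and denote the resulting stack by $\fA$. As $X$ is flat over $S$ and $B$ is smooth, $R\pi_*H^k$ is perfect on $B\times S$ and commutes with base change in $S$. So \eqref{eq:CM} defines a line bundle $\lambda(X)$ on $B\times S$, whose degree on $B$ is determined by $h(j,k)$.

A \emph{filtration} $F$ of $E$ will mean a finite decreasing filtration by saturated subsheaves $F^w$, $w\in\Z$. Its \emph{type} $\xi\in\Z^N$ lists the weights in non-increasing order, with $w$ repeated $\rk\gr^w$ times. We write $\bar\xi$ for their mean, and call $F$ \emph{trivial} if it has one weight. The closure $\X$ of $X\times\C^*$ in the projectivised Rees sheaf $\pr(\bigoplus F^wt^{-w})$ is a fibration degeneration. We call $F$ and $\X$ \emph{special} if the generic fibre of $\X_0\subset\pr(\gr E)$ lies in $\M$. Set
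$$\nu(F)=\sum_w\Big(\frac{\rk F^w}NP_E-P_{F^w}\Big),\qquad \omega(F)=w(j,k)-k\bar\xi\,h(j,k).$$
Summation by parts gives
\begin{equation}\label{eq:leading}
\nu(F)=-\frac{j^{n-1}}{(n-1)!}\sum_w(w-\bar\xi)\deg\gr^wE+O(j^{n-2}).
\end{equation}

\begin{definition}\label{def:gieseker}
A Fano fibration is \emph{Gieseker semistable} if every special filtration has $\nu(F)\succeq0$, and $\omega(F)\succeq0$ when $\nu(F)=0$. It is \emph{Gieseker stable} if, moreover, only trivial special filtrations have $\nu(F)=\omega(F)=0$.
\end{definition}

Special degenerations have $\W_0=0$, because $\lambda$ descends to $M$. In particular they are all trivial when the general fibre is K-stable.

\section{Covariants of the K-moduli stack}\label{sec:covariants}

\subsection{Minimising the CM degree}
Proposition \ref{CMmin} is known; see \cite[Remark 7.9]{Xusurvey}, and \cite{Oda,Hat2} for the general principle. We include a proof of the form we need. It uses the following standard application of basis type divisors \cite{FO,BJ}, which is needed again in Section \ref{sec:compare}.

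Let $D$ be a prime divisor in a smooth variety $T$, with local equation $t$. Let $(X',H')\to T$ be a family of K-semistable Fano varieties, scaled so that the $\Q$-line bundle $H'$ is anticanonical on fibres. Let $(X,H)\to T$ be a relatively polarised variety with the same generic fibre. For divisible $k$, choose a basis $u_1,\dots,u_{N_k}$ of $\pi_*(kH')$ at the generic point of $D$, such that the $t^{c_i}u_i$ form a basis of $\pi_*(kH)$. Put $\phi_D=\lim\sum c_i/(kN_k)$. On a common resolution, write $H=H'-G$ and $K=K_{X'}+\sum a_PP$.

\begin{lemma}\label{basis}
If the prime divisor $P$ dominates $D$, then $\ord_PG\leq a_P+\phi_D\ord_Pt$.
\end{lemma}

\begin{proof}
We have $c_i\ord_Pt+\ord_Pu_i\geq k\ord_PG$ for each $i$. Averaging, with $\Delta_k=\sum\operatorname{div}(u_i)/(kN_k)$, gives
$$\ord_PG\leq\ord_P\Delta_k+(\phi_D+o(1))\ord_Pt.$$
The divisor $\Delta_k$ restricts to a basis type divisor on the K-semistable fibre over the generic point of $D$. By \cite{FO,BJ}, its log canonical threshold there is at least $\delta_k$, where $\lim\delta_k\geq1$. Inversion of adjunction gives $\delta_k\ord_P\Delta_k\leq a_P+1-\ord_Pt\leq a_P$. Now let $k\to\infty$.
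\end{proof}

Let $(X,H)$ be a flat polarised family over a smooth pointed curve $(\Gamma,0)$, lying in $\M$ over $\Gamma\setminus0$. The $s_i$ are rational sections of $\lambda(X,H)$, and we put $e(X)=\min_i\ord_0s_i$.

\begin{proposition}\label{CMmin}
We have $e(X)\geq0$. If $e(X)=0$, the normalisation of $X$ is a family in $\M$.
\end{proposition}

\begin{proof}
Base change multiplies $e$ by the ramification index. Normalisation changes $e$ by $\kappa\theta(q)$, where $q$ is the Hilbert polynomial of a sheaf of dimension at most $m$, so it does not increase $e$. To prove the inequality we may thus assume that $X$ is normal. Since $M$ is proper, we may also assume that $X$ agrees away from $0$ with a family $X'$ in $\M$. Then $e(X')=0$.

Compactify both families in the same way, and scale the polarisations as in Lemma \ref{basis}. By Riemann--Roch, $\deg\lambda$ is a positive multiple of $\frac m{m+1}H^{m+1}+K_{X/\Gamma}.H^m$. Hence $e(X)$ is a positive multiple of
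$$\frac{H'^{m+1}-H^{m+1}}{m+1}+H^m.\Big(\sum a_PP-G\Big).$$
The first term equals $v\phi_0$. The second is at least $-v\phi_0$ by Lemma \ref{basis}. So $e(X)\geq0$. Testing on curves, we deduce that
\begin{equation}\label{eq:regular}
\text{each $s_i$ is regular on the normalisation $\overline Z$ of the reduced closure of $Z$ in $\Hilb$.}
\end{equation}

Suppose $e(X)=0$. The normalisation also has $e=0$, so assume $X$ normal. After a base change which is \'etale over $0$, complete the family over a projective curve by adding fibres in $\M$. Its CM degree is then the degree of the moduli map. By the first part no other model has smaller degree, even after base change. Li--Xu construct, after base change, a model of strictly smaller degree unless $X$ is already an anticanonically polarised $\Q$-Gorenstein family of klt Fano varieties \cite[Theorem 1]{LX}. So $X$ is such a family.

It remains to show that $X_0$ is K-semistable. After replacing $r$ by a multiple, a given test configuration of $X_0$ is induced by a one-parameter subgroup of $\GL(V)$. Some $s_i$ is non-zero at a point of $\overline Z$ above $[X_0]$. By \eqref{eq:regular}, it gives a non-zero regular invariant section of the CM bundle of the test configuration. The order of this section at the origin is $\kappa\DF$, so $\DF\geq0$.
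\end{proof}

\subsection{Systems of covariants}

\begin{definition}
A \emph{system of covariants} $\tau$ is a collection of equivariant maps
$$\tau_1,\dots,\tau_b:V^{\otimes a}\otimes\scO_Z\to V^{\otimes a}\otimes\lambda^l,$$
including the maps $s_i^l\cdot\mathrm{Id}$, whose matrix entries divided by $s_i^l$ generate the algebra $\scO(Z_i)$ for every $i$.
\end{definition}

If $\tau$ is such a system, then so is $s^q\tau=(s_i^q\tau_j)_{i,j}$. Using $V\subset\Hom(V^{\otimes(N-1)},\det V)$, we view $\tau$ as taking values in
$$W=\Hom\big((V^{\otimes aN})^{\oplus b},(\det V)^a\big),$$
a representation of $\PGL(V)$. Let $\mathbf P$ be the space of lines in $W$.

\begin{lemma}\label{embedding}
Systems of covariants exist, and each defines a closed immersion $Z\to\mathbf P^{ss}$.
\end{lemma}

\begin{proof}
As the $Z_i$ are affine, for large $l$ there is a finite dimensional subrepresentation of $H^0(Z,\lambda^l)$ which generates each $\scO(Z_i)$ after division by $s_i^l$. Its irreducible summands are representations of $\PGL(V)$, so they occur in $\End(V^{\otimes a})$ for large $a$. This gives a system.

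The trace of the component $s_i^l\cdot\mathrm{Id}$ extends to an invariant linear form on $W$. The set $Z_i$ is the preimage of the affine chart of this form, and embeds in that chart as a closed subscheme. Thus $Z$ is a saturated open subset of its closure $Z'$ in $\mathbf P^{ss}$. So $M$ is open and dense in the quotient of $Z'$. Since $M$ is proper, it is the whole quotient, and $Z=Z'$.
\end{proof}

\subsection{Extension across singular fibres}
A Fano fibration pulls $\tau_j$ back to a rational map $E^{\otimes a}\dashrightarrow E^{\otimes a}\otimes\lambda(X)^l$. One would like to clear its poles by multiplying by the $s_i$ on $\overline Z$. However, the $s_i$ need not vanish on the whole boundary of $\overline Z$, since a model with $e=0$ may be a linear projection of a family in $\M$. We therefore clear the poles on the universal family.

\begin{theorem}\label{extension}
There is a system of covariants which is regular in codimension one on every normal Fano fibration. On such a fibration the $s_i$ are regular, and the fibration is a family in $\M$ at the generic point of any divisor on which they do not all vanish.
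\end{theorem}

\begin{proof}
Start with any system $\tau$. Let $\U$ be the normalisation of the $a$-fold fibre power of the universal family over $\overline Z$. Over the preimage of $Z$ this fibre power is already normal; call that dense open set $\U^\circ$. For $u\in V^{\otimes a}$, evaluating $\tau_j(u)$ at $a$ points of a fibre gives a section $\sigma$ of $\scO(1,\dots,1)\otimes\lambda^l$ on $\U^\circ$.

We claim that $\sigma$ is regular on $\{s_i\neq0\}\subset\U$. If not, it has a pole along some curve $(\Gamma,0)\to\{s_i\neq0\}$ which sends $\Gamma\setminus0$ into $\U^\circ$. This curve gives a flat family $X\subset\pr(V)\times\Gamma$ with $a$ sections, and $e(X)=0$. By Proposition \ref{CMmin}, the normalisation $X^\nu$ is a family in $\M$. Its sheaf of sections $E^\nu$ contains $V\otimes\scO_\Gamma$. Also $\lambda(X^\nu)=\lambda(X)$, since $s_i$ generates both. Hence $\tau_j(u)$ is a regular section of $(E^\nu)^{\otimes a}\otimes\lambda^l$. The $a$ sections lift to $X^\nu$, and evaluating along them shows that $\sigma$ has no pole. This proves the claim.

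By the claim and \eqref{eq:regular}, there is a $q$ such that $s_i^q\sigma$ is regular on $\U$ for all $i,j,u$. We show that $s^{q+a}\tau$ has the required property.

Let $(X,E)$ be a normal fibration. Its restriction to a general complete intersection curve $\Gamma$ is flat, and is normal by Bertini's theorem. It still satisfies $E=\pi_*H$, as the equations of $\Gamma$ form a regular sequence on each $R^i\pi_*H$. So all assertions may be checked at a point $0\in\Gamma$, with uniformiser $t$. Those concerning the $s_i$ follow from Proposition \ref{CMmin}. If $e(X)=0$, the family lies in $\M$ and $\tau$ is regular. Assume then that $e(X)>0$, so that $t$ divides every $s_i$.

Trivialise $E$. Make a base change $t=t'^{\,d}$ after which the classifying map lifts to $\overline Z$ and the normalised pullback $X'$ has reduced fibres. Put $E'=\pi_*(H|_{X'})$. The $a$-fold fibre power of $X'$ has normal generic fibre and reduced special fibre, so it is normal. It therefore maps to $\U$, and the K\"unneth formula gives
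$$s_i^q\tau_j(E^{\otimes a})\subset E'^{\otimes a}\otimes\lambda^{l+q}.$$
After completing at $0$, the $d$-th roots of unity act on $E'$. Their invariants are $E$, because $X$ is normal and $E=\pi_*H$. An eigenvector in $E'$ becomes invariant on multiplication by $t'^{\,c}$ for some $0\leq c<d$. Thus $tE'\subset E\otimes\C[[t']]$. It follows that $t^as_i^q\tau_j$ is regular, and hence so is $s_i^{q+a}\tau_j$.
\end{proof}

\section{Projectivity of the moduli space}\label{sec:moduli}

\subsection{From fibrations to tensors}

\begin{lemma}\label{closed}
Let $S$ be of finite type and let $U\subset B\times S$ be an open set meeting every fibre. Let $\scG$ be a coherent sheaf and $A$ a line bundle on $B\times S$, and let $\psi:\scG|_U\to A|_U$. The conditions on $T\to S$ that $\psi_T$ vanish, and that $\psi_T$ extend to $B\times T$, are represented by closed subschemes of $S$.
\end{lemma}

\begin{proof}
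Locally on $S$ there is an $S$-flat effective Cartier divisor $D$ containing the complement of $U$. After replacing $D$ by a multiple, $\psi$ extends to $\scG\to A(D)$. The two conditions are the vanishing of this map and of its composite with $A(D)\to A(D)|_D$. Both targets are $S$-flat, so these are closed conditions \cite[III.7.7.8]{EGA}.
\end{proof}

Applied to an ideal sheaf, the lemma shows that it is a closed condition for a morphism defined on $U$ to factor through a given closed subscheme. Thus $\fA$ is locally closed in the relative Hilbert scheme of $\pr(E)$ over the stack of torsion-free sheaves. In particular it is algebraic and locally of finite type.

Normal fibrations form an open substack $\fN\subset\fA$. Indeed, normality and integrality are open in flat proper families. The condition $E=\pi_*H$ says that the perfect complex $\operatorname{cone}(E\to R\pi_*H)$ is fibrewise exact in degrees at most zero, which is also open \cite[IV.12.3.3]{EGA}. We define $\fF$ to be the scheme-theoretic closure of $\fN$.

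Given a system $\tau$, a family of Fano fibrations carries a map
\begin{equation}\label{eq:tensor}
\phi:(E^{\otimes aN})^{\oplus b}\to(\det E)^a\otimes A,\qquad A=\lambda(X)^l,
\end{equation}
defined on $U$. Let $\fA_\tau\subset\fA$ be the closed substack on which $\phi$ extends. At its points $A$ has fixed degree and a non-zero section $s_i^l$. So $A$ lies in a fixed finite union $R$ of components of $\Pic B$.

A \emph{tensor} is a triple $(E,A,\phi)$, where $E$ is torsion-free with Hilbert polynomial $P_E$, the class of $A$ lies in $R$, and $\phi$ is any non-zero map of the form \eqref{eq:tensor}. Let $\fT$ be the stack of tensors whose value at the generic point of $B$ lies in $\mathbf P^{ss}$.

\begin{proposition}\label{projective}
The morphism $\fA_\tau\to\fT$ identifies $\fA_\tau$ with a closed substack of the relative Hilbert scheme of $\pr(E)$ over $\fT$.
\end{proposition}

\begin{proof}
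Consider a family of tensors in $\fT$ over $S$, together with a flat family $X\subset\pr(E)$ with polynomial $h(j,k)$. There is an open set $U$, meeting every fibre, over which $E$ is locally free, $X$ is flat and $\phi$ is semistable. Locally on $U$ we obtain a map to $\Hilb\times\mathbf P^{ss}$. By Lemma \ref{embedding}, $Z$ is closed in this product. So factoring through $Z$ is a closed condition on $S$.

When this condition holds, $(X,E)$ is a family of Fano fibrations, and there is a unique isomorphism $A|_U\cong\lambda(X)^l|_U$ taking $\phi$ to the tensor of $X$. By Lemma \ref{closed}, it is a further closed condition that this isomorphism and its inverse extend. Together these conditions cut out $\fA_\tau$.
\end{proof}

\subsection{Stability of tensors}
A filtration $F$ of $E$ induces a filtration of the generic fibre of the associated bundle $W(E)\otimes A$. Put $\mu(F)=-\max\{w:\phi\in F^w\}$. In a basis splitting $F$ at the generic point, $-\mu(F)$ is the minimum of $\langle\chi,\xi\rangle$ over the weights $\chi$ of $W$ which occur in $\phi$. Call $F$ \emph{admissible} if $\phi\in F^0$.

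If $\phi$ is generically semistable then $\mu(F)\geq0$, and $F$ is admissible exactly when the limit of $\phi$ is generically semistable. By Lemma \ref{embedding}, \emph{a filtration of a Fano fibration is special if and only if it is admissible for its tensor}.

Cut $\R^N$ into cones by the kernels of the coordinates, the roots, the weights of $W$ and their differences. Let $\Xi$ be the finite set of primitive generators of the rays. The type of any $F$ is a positive combination $\xi=\sum c_i\xi_i$ of the generators of the smallest cone containing it. A basis splitting $F$ defines filtrations $F_i$ of type $\xi_i$, whose subsheaves are among those of $F$. They are admissible if $F$ is, and
\begin{equation}\label{eq:linear}
\nu(F)=\sum c_i\nu(F_i),\qquad\mu(F)=\sum c_i\mu(F_i).
\end{equation}

\begin{lemma}\label{HN}
Let $(E,A,\phi)$ be a tensor, and let $d\in\R^N$ list the Harder--Narasimhan slopes of $E$. There is an admissible filtration, made of terms of the Harder--Narasimhan filtration, whose type satisfies $|\xi-d|\leq C$. The constant depends only on $W$ and $\deg A$.
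\end{lemma}

\begin{proof}
Tensor products of slope semistable sheaves are semistable modulo torsion \cite[Theorem 3.1.4]{HL}, and semistable sheaves of negative slope have no sections. So in a basis splitting the Harder--Narasimhan filtration, each weight $\chi$ occurring in $\phi$ satisfies $\langle\chi,d\rangle\geq-\deg A$.

Consider all roots and weights $\chi$ with $\langle\chi,d\rangle\geq-|\deg A|$, and the rational cone on which all of them are non-negative. Only finitely many cones arise in this way. By Hoffman's bound \cite{Hof}, $d$ is at bounded distance from this cone, and hence from a lattice point $\xi$ in it. The inequalities for the roots show that $\xi$ weights a coarsening of the Harder--Narasimhan filtration. Those for the weights show that this filtration is admissible.
\end{proof}

Call a tensor in $\fT$ \emph{semistable} if $\nu(F)\succeq0$ for all admissible $F$. The next result is due to G\'omez--Sols and Schmitt. We repeat Schmitt's argument \cite[Theorem 3.3.1]{Sch}, since our line bundle $A$ varies.

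\begin{proposition}\label{tensors}
Semistable tensors form an open substack $\fT^{ss}=[Q/G]$ of $\fT$. Here $G$ is a general linear group whose scalars act trivially on $Q$, and there is a good quotient $Q\to Q_0$ with $Q_0$ projective.
\end{proposition}

\begin{proof}
Let $\delta=\delta_1j^{n-1}$ with $\delta_1>0$ rational. An arbitrary tensor is called $\delta$-semistable if $\nu(F)+\delta\mu(F)\succeq0$ for all $F$. The construction of G\'omez--Sols gives the stated presentation for $\delta$-semistable tensors \cite[Theorem 1.8 and Section 3]{GS}. So it suffices to show that the two notions agree for large $\delta_1$.

Suppose the tensor is semistable. For the filtration of Lemma \ref{HN}, equation \eqref{eq:leading} gives
$$0\leq-\sum_i(\xi_i-\bar\xi)d_i\leq-|\xi-\bar\xi|^2+C|\xi-\bar\xi|.$$
Hence $d$ is bounded. Therefore $\nu(F)\succeq-C'j^{n-1}$ for all $F$ with type in $\Xi$. Such an $F$ is either admissible or has $\mu(F)\geq1$. By \eqref{eq:linear}, the tensor is $\delta$-semistable once $\delta_1>C'$.

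Conversely, a $\delta$-semistable tensor has $\nu(F)\succeq0$ for admissible $F$. Suppose its generic value is unstable. Kempf's optimal filtration $F$ is defined over $\C(B)$ \cite{Kem}. Its type lies in a finite set and has $\bar\xi=0$, and $w=-\mu(F)\geq1$. The component of $\phi$ of weight $w$ is semistable for the subgroup of the Levi factor orthogonal to $\xi$ \cite[Proposition 1.12]{RR}. An invariant polynomial of sufficiently divisible degree $e$ then gives a non-zero section of
$$A^e\otimes\bigotimes_u(\det\gr^uE)^{ewu/|\xi|^2}.$$
Thus $-\sum u\deg\gr^uE\leq|\xi|^2\deg A/w$. So $\nu(F)\preceq C''j^{n-1}$, which contradicts $\delta$-semistability once $\delta_1>C''$.
\end{proof}

\begin{lemma}\label{graded}
The equivariant degenerations of a semistable tensor inside $\fT^{ss}$ are those given by admissible filtrations with $\nu(F)=0$.
\end{lemma}

\begin{proof}
A degeneration inside $\fT$ comes from an admissible filtration $F$, and has central fibre $(\gr E,A,\phi_0)$ with $\phi_0$ invariant. The grading and its opposite define admissible filtrations of the central fibre, with weights $\pm\nu(F)$. So $\nu(F)=0$ if the central fibre is semistable.

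Conversely let $\nu(F)=0$, and suppose an admissible filtration $F'$ of the central fibre has $\nu(F')\prec0$. Replace its subsheaves by the saturations of their limits under $\C^*$. This preserves admissibility and does not increase $\nu$, so we may assume $F'$ is graded. Choose a basis at the generic point which splits $F$, and whose image in $\gr E$ splits $F'$. Let $\xi$ and $\xi'$ be the two lists of weights. For $c\gg0$, the weights $c\xi+\xi'$ define an admissible filtration of $E$ with $\nu=c\nu(F)+\nu(F')\prec0$. This is a contradiction.
\end{proof}

\subsection{Relative GIT}

\begin{proposition}\label{relative}
The conclusions of Theorem \ref{main} hold with $\fF$ replaced by any closed substack $\mathfrak G\subset\fA_\tau$.
\end{proposition}

\begin{proof}
Gieseker semistable fibrations have semistable tensors, so we work on $Q'=\mathfrak G\times_{\fT}Q$. By Proposition \ref{projective} this scheme is projective over $Q$. Fix a point $x\in B$. For $k\gg j\gg0$, the line bundle
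$$\scL_{j,k}=\det R\Gamma(X,k(jL+H))^{N}\otimes\big((\det E)|_x\big)^{-kh(j,k)}$$
is relatively ample, and the scalars act trivially on it.

Over each affine open subset of $Q_0$, the scheme $Q'$ is projective over an affine scheme. Relative GIT thus gives an open semistable locus in $Q'$, with a good quotient which is projective over $Q_0$, and an open stable locus on which the quotient is geometric. Since $Q_0$ is projective, so is the quotient.

By the relative Hilbert--Mumford criterion \cite{GHH}, a point is semistable if and only if its weight is non-negative for every one-parameter subgroup along which it has a limit. It is stable if and only if these weights are positive for non-central subgroups. A limit exists in $Q'$ exactly when it exists in $Q$. By Lemma \ref{graded}, the subgroups in question give exactly the special filtrations with $\nu(F)=0$. The limit is the central fibre of the special degeneration, and the weight is $N\omega(F)(j,k)$.

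It remains to find one pair $(j,k)$ which tests all these filtrations. Let $T$ be a maximal torus in the special linear subgroup of $G$. Cover $Q_0$ by finitely many affine open sets. Over each, embed $Q'$ equivariantly as a closed subscheme of the product of a representation of $T$ and a projectivised representation. Cut the space of cocharacters into strictly convex rational cones, using the kernels of the weights of the first representation and of the differences of weights of the second.

If a point has a limit along a cocharacter, its orbit map extends to the affine toric variety of the smallest cone containing that cocharacter. So the point has limits along the generators of this cone, and the weight of every linearised line bundle is linear on the cone. It therefore suffices to test the finitely many generators. For each of them, $\omega$ is locally constant on the fixed locus, so finitely many polynomials occur. Choose $k\gg j\gg0$ so that each of these takes its eventual sign at $(j,k)$. Then GIT stability and semistability are Gieseker stability and semistability.
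\end{proof}

\subsection{Completing the argument}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\tau$ as in Theorem \ref{extension}. A map to a line bundle on $B$ which is regular in codimension one is regular. So $\fA_\tau$ contains every point of $\fN$, and hence contains $\fF_{\mathrm{red}}$. Proposition \ref{relative} proves the theorem for $\fF_{\mathrm{red}}$. In particular the Gieseker semistable locus $\fF^{ss}$ is open and quasi-compact.

To treat the scheme structure, let $S$ be a finite type atlas of $\fN\cap\fF^{ss}$. Let $U\subset B\times S$ be the largest open set over which the family lies in $\M$. Fix $i$. By Theorem \ref{extension} and Lemma \ref{closed}, $s_i$ is regular on $B\times S_{\mathrm{red}}$. Work on an affine open subset of $B\times S$ where the line bundles are trivial, and lift this section to a regular function $\tilde s$.

By Theorem \ref{extension} again, the complement of $U$ in $\{\tilde s\neq0\}$ has codimension at least two in each fibre. So $s_i$ and $\phi$ extend to $U'=U\cup\{\tilde s\neq0\}$. On $U'$ we have $s_i=\tilde s+\epsilon$ with $\epsilon$ nilpotent. Each of the finitely many non-zero maps $\epsilon^c\phi$ extends across the complement of $U'$ after multiplication by a power of $\tilde s$. By the binomial theorem, $s_i^q\phi$ is regular for $q\gg0$.

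Thus $\fA_{s^q\tau}$ contains $\fN\cap\fF^{ss}$, and so contains $\fF^{ss}$ by schematic density. Now apply Proposition \ref{relative} to $\fF\cap\fA_{s^q\tau}$.
\end{proof}

\begin{remark}
Covariants are automatically regular on families in $\M$. If one takes the closure of these families only, the proof uses nothing about $Z$ beyond the conclusions of Theorem \ref{kmoduli}. It therefore compactifies the families over $B$ for any moduli problem with those properties, such as that of stable curves.
\end{remark}

\section{Comparing the stability notions}\label{sec:compare}

\subsection{Special degenerations}
Let $(X,H)\to B$ be a K-semistable family, with $E=R_1$, and let $F$ be special. Outside a closed set of codimension two, $F$ is a filtration by subbundles. Over this open set $B^\circ$, the tensor extends to the Rees bundle with its invariant components $s_i^l$ unchanged. By Lemma \ref{embedding}, the special degeneration is then a family in $\M$ over $B^\circ\times\C$. In particular $F$ induces a saturated filtration of every $R_k$.

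\begin{theorem}\label{special}
A K-semistable family is semistable if and only if $\W_1\geq0$ for all special degenerations. It is stable if and only if $\W_1>0$ for all non-trivial special degenerations.
\end{theorem}

\begin{proof}
The conditions are clearly necessary, and $\W_0\geq0$ always holds. Let $\X$ be a fibration degeneration with $\W_0=0$. Normalising does not increase the Donaldson--Futaki invariant, so we may assume $\X$ is normal. By Proposition \ref{CMmin}, the test configuration of a general fibre is a family of K-semistable Fano varieties. Hence $\X$ agrees over an open subset of $B$ with a special degeneration $\X^s$, which is trivial exactly when $\X$ has norm zero. It suffices to prove that $\W_1(\X)\geq\W_1(\X^s)$.

Restrict to a general complete intersection curve $\Gamma$, and compactify over $S=\Gamma\times\pr^1$. Scale $\H$ and $\H^s$ to be anticanonical on general fibres. The two polarised families agree outside finitely many points of $S$, and all fibres of $\X^s$ are K-semistable. By \cite[Section 2.5]{DS}, up to a positive factor,
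\begin{equation}\label{eq:W1}
\W_1=\tfrac m{m+2}\H^{m+2}+K_{\X/\pr^1}.\H^{m+1}+c\,L.\H^{m+1},
\end{equation}
where $c$ depends only on $X|_\Gamma$.

Choose a smooth blowup $\tilde S\to S$ over which the main component of the pullback of $\X$ is flat. Let $\Y$ be a common resolution of this component and $\tilde\X^s=\X^s\times_S\tilde S$. Write $\H=\H^s-G$ and $K_\Y=K_{\tilde\X^s}+\sum a_PP$. Now $K_{\X^s}+\H^s$ is pulled back from $S$, and such a class has the same intersection with $\H^{m+1}$ and $(\H^s)^{m+1}$. So \eqref{eq:W1} gives
\begin{equation}\label{eq:difference}
\W_1(\X)-\W_1(\X^s)=\tfrac2{m+2}\big((\H^s)^{m+2}-\H^{m+2}\big)+\H^{m+1}.\Big(K_{\tilde S/S}+\sum a_PP-G\Big).
\end{equation}

For large divisible $k$, the sheaf $\pi_*(k\H)$ has finite colength $\ell_k$ in the bundle $\pi_*(k\H^s)$, whose rank is $N_k\sim vk^m/m!$. It generates a locally free subsheaf of the pullback of this bundle to $\tilde S$. So the Fitting ideal of the quotient generates $\scO_{\tilde S}(-\Phi_k)$ for an exceptional divisor $\Phi_k$. By Riemann--Roch, $\Phi=\lim\Phi_k/(kN_k)$ exists, and
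$$\H^{m+1}.\Phi=-(m+1)v\,\Phi^2,\qquad \ell_k=\big((\H^s)^{m+2}-\H^{m+2}\big)\frac{k^{m+2}}{(m+2)!}+O(k^{m+1}).$$

A divisor $P$ has $\H^{m+1}.P=0$ if it lies over a point of $\tilde S$ or is exceptional over $\X$. If $P$ dominates an exceptional curve, then $\H^{m+1}.P\geq0$ and Lemma \ref{basis} applies. As $K_{\tilde S/S}$ is effective, the last term of \eqref{eq:difference} is at least $-\H^{m+1}.\Phi=(m+1)v\Phi^2$.

For the first term, work at one point of $S$. The coordinate flag filters a finite colength submodule of $\scO^{N_k}$, with graded pieces ideals $\mathfrak a_i$. Its Fitting ideal contains $\prod\mathfrak a_i$. Teissier's Minkowski inequality \cite{Tei}, the Cauchy--Schwarz inequality and Lech's inequality \cite{Lech} give, in turn,
$$\operatorname{mult}\Big(\prod\mathfrak a_i\Big)\leq\Big(\sum\operatorname{mult}(\mathfrak a_i)^{1/2}\Big)^2\leq N_k\sum\operatorname{mult}(\mathfrak a_i)\leq2N_k\sum\operatorname{length}(\scO/\mathfrak a_i).$$
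Summing over the points, $-\Phi_k^2\leq2N_k\ell_k$. In the limit, the first term of \eqref{eq:difference} is at least $-(m+1)v\Phi^2$. The two bounds add up to zero.
\end{proof}

\subsection{Large exponents}
Replace $L$ by a multiple. By Flenner's theorem \cite[Theorem 7.1.1]{HL}, we may then assume that the Harder--Narasimhan filtration of a sheaf of rank $N$ restricts to the Harder--Narasimhan filtration on a general complete intersection curve $\Gamma$ of members of $|L|$. We collect three facts about a family in $\M$ over a smooth projective curve.

\begin{enumerate}[(a)]
\item \emph{If $\C^*$ acts on the fibres, then $\sum w\rho_{k,w}$, $\sum d_{k,w}$ and $\sum wd_{k,w}$ are polynomials in $k\geq1$, of degrees at most $m+1$, $m+1$ and $m+2$.} Indeed, they are computed by Euler characteristics of the family and of the associated fibre bundles over $\pr^1$. In particular $\beta(\infty)=\lim\beta(k)$ exists.

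\item \emph{Let $\Var_k(\xi)=\sum(w-\bar w_k)^2\rho_{k,w}/(k^2h(k))$, where the action has weights $\xi$ on $R_1$. Then $\Var_k(\xi)\geq c|\xi-\bar\xi|^2$, with $c>0$ depending only on $h$.} To see this, let $x_\pm$ be sections of highest and lowest weight on a fibre, and put $i=\lfloor k/3\rfloor$. The subspaces $x_\pm^{k-i}R_i$ of $R_k$ have dimension $h(i)$. Their weights are separated by at least $k(\max\xi-\min\xi)/3$, and $h(i)/h(k)$ is bounded below.

\item \emph{Let $\scG$ be a coherent sheaf on $\M$. If $\deg\lambda$ and the Harder--Narasimhan slopes of $R_1$ are bounded, then the slopes of locally free quotients of the pullback of $\scG$ are bounded below.} Indeed, $\lambda$ is ample on $Z$. So $\scG$ is a quotient of a bundle associated with $R_1$ by a representation of $\GL(V)$, twisted by a power of $\lambda$.
\end{enumerate}

For a special degeneration, $\W_1$ has the sign of $\beta(\infty)$. To check this, restrict to $\Gamma$, and twist and scale so that $\H=-K_{\X/\Gamma\times\pr^1}$. Then $\W_0=0$ says that $L.\H^{m+1}=0$, so $\bar w_k/k\to0$. By \eqref{eq:W1} and Riemann--Roch, both numbers are positive multiples of $-\H^{m+2}$.

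The special filtrations of $R_k$ are, up to a shift of weights, those induced by special filtrations of $R_1$. This is because both describe the K-semistable degenerations of the generic fibre. By \eqref{eq:leading}, the coefficient of $j^{n-1}$ in $\nu$, computed on $R_k$, is a positive multiple of $\beta(k)$. Thus we must compare the signs of $\beta(k)$ and $\beta(\infty)$.

\begin{lemma}\label{bounded}
Fix $h(j,k)$. Suppose that for some $k\in\{1,2,\dots,\infty\}$ we have $\beta(k)\geq0$ for all special filtrations. Then the Harder--Narasimhan slopes of $R_1$ are bounded, independently of $k$ and of the family.
\end{lemma}

\begin{proof}
Take the filtration of Lemma \ref{HN}, of type $\xi$. Note that $\bar\xi$ is bounded. The central fibre restricts over $\Gamma$ to a family in $\M$ with a fibrewise $\C^*$-action. Twist this family by the $\C^*$-bundle of a line bundle of degree $-1$. The new family has degrees $d'_{k,w}=d_{k,w}-w\rho_{k,w}$, and has the same map to $M$. The slopes of its bundle $R_1$ are the entries of $d-\xi$, so they are bounded.

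By (c), applied to $R_k$ and its dual, the $d'_{k,w}$ are bounded for $k\leq m+3$. By (a) and interpolation, the new family has $|\beta'(k)|\leq C|\xi|$ for all $k$. Then (b) gives
$$0\leq\beta(k)=\beta'(k)-\Var_k(\xi)\leq C|\xi|-c|\xi-\bar\xi|^2.$$
So $\xi$ is bounded, and hence so is $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
By Lemma \ref{bounded}, we may restrict to families for which the slopes of $R_1$ are bounded. Each $\beta(k)$ is additive for the decomposition in \eqref{eq:linear}. Indeed, the bundle and the tensor extend over the product of $\Gamma$ with the toric variety of the cone, and the ranks and degrees can be read off over its fixed point. By Theorem \ref{special}, it therefore suffices to prove the following for each $\xi\in\Xi$: for $k\geq k_0$, if a special filtration of type $\xi$ has $\beta(\infty)\neq0$, then $\beta(k)$ has the same sign.

Let $\scP$ be the scheme of pairs consisting of a point of $Z$ and an admissible filtration of $V$ of type $\xi$. It is projective over $Z$, and carries equivariant bundles $\gr^wR_k$. Let $\scL_i$ run over their determinants for $k\leq m+3$. By (a), on each connected component of $\scP$ there are $\Q$-line bundles
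$$\scN(k)=\sum_i\epsilon_i(k)\scL_i,\qquad\epsilon_i(k)\to\epsilon_i(\infty)\in\Q,$$
whose degree on any curve in $[\scP/\GL(V)]$ is $\beta(k)$.

We claim that $\scN(\infty)$ is ample over $Z$. Ampleness on fibres is an open condition, and each orbit closure contains a closed orbit. So it is enough to consider a point with closed orbit. Let $K$ be the identity component of its stabiliser, a reductive group. Every admissible filtration at this point gives a product test configuration, and so comes from a cocharacter $\zeta$ of $K$. The reduced fibre of $\scP$ is thus a finite union of flag varieties $K/P_\zeta$.

Take $\zeta$ dominant, and consider the Schubert curve of a simple root $\alpha$ with $\langle\alpha,\zeta\rangle>0$. On this curve, a weight $\chi$ of $R_k$ contributes $-\langle\chi,\alpha^\vee\rangle$ to the degree of its graded piece. So $k^2\beta(k)$ is the covariance of the weights of $\zeta$ and $\alpha^\vee$. Invariance under the reflection in $\alpha$ gives
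$$\beta(k)=\tfrac12\langle\alpha,\zeta\rangle\Var_k(\alpha^\vee).$$
By (b) the limit is positive. A line bundle on a flag variety which is positive on the Schubert curves is ample, so the claim follows.

Consequently $\scN(\infty)\pm\epsilon\scL_i$ is relatively ample for small rational $\epsilon>0$. A power of such a bundle is a quotient of the pullback of a coherent sheaf on $\M$. So (c) gives $|\deg\scL_i|\leq\epsilon^{-1}(\beta(\infty)+C)$ on our curves. Therefore
$$|\beta(k)-\beta(\infty)|\leq o(1)\,(|\beta(\infty)|+1),$$
uniformly as $k\to\infty$. The numbers $\beta(\infty)$ have bounded denominators, and the result follows.
\end{proof}

\subsection{A family with no semistable limit}

\begin{proof}[Proof of Theorem \ref{failure}]
The members of a Lefschetz pencil of cubic surfaces have at most one node, so they are K-stable \cite{OSS}. Let $X_s\to\pr^1$ be the pullback of the pencil under $z\mapsto(z/s)^2$. By Theorem \ref{special}, each $X_s$ is stable. The pencil has $\deg R_k=\binom k3$ and $a_0=a_1=\frac32$, so
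\begin{equation}\label{eq:degree}
\frac{\deg\lambda(X_s)}{\kappa a_0}=2\cdot\frac{1/6+1/2}{3/2}=\frac89.
\end{equation}
This ratio is unchanged by taking powers of the polarisation or twisting it from the base.

Let $\Y\to\pr^1\times\Delta$ be a polarised extension of a base change of this family, flat over the smooth pointed curve $\Delta$. Suppose the generic fibre of its central member $X_0\to\pr^1$ is anticanonically polarised and K-semistable. The map $(z/s)^2$ is defined away from $(0,0)$, and equals $\infty$ when $s=0$. Let $Y$ be the member of the pencil at $\infty$. By uniqueness of K-stable limits \cite{BX}, $\Y$ agrees with the pullback of the pencil outside finitely many points. So $X_0$ is generically the trivial family with fibre $Y$.

Choose an $s_i$ which does not vanish at $Y$. By Hartogs' theorem on $\pr^1\times\Delta$, it is a nowhere vanishing section of $\lambda(X_0)$ over $\pr^1\setminus\{0\}$. Thus the whole CM degree of $X_0$ is concentrated at $0$. We destabilise $X_0$ by moving this degree onto an exceptional curve.

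Let $S$ be the blowup of $\pr^1\times\C$ at $(0,0)$, with exceptional curve $C$. Let $D$ be the strict transform of $\{0\}\times\C$, and let $p=C\cap D$. Over $S\setminus C$, take the pullback of $X_0$. Over an invariant neighbourhood of $C\setminus p$ disjoint from $D$, take the trivial family with fibre $Y$. These glue to an equivariant polarised family over $S\setminus p$. Embed it in the projectivisation of an equivariant coherent sheaf, extend the sheaf over $p$, and take the scheme-theoretic closure. We obtain $(\X,\H)\to S$, flat over $\C$. For $c\gg0$, the pair $(\X,\H-cC)$ is a fibration degeneration of $X_0$. It is trivial over a general point of $\pr^1$, so $\W_0=0$.

Let $d(k)$ be the degree of $R\pi_*\H^k$ on $C$. The section $s_i$ trivialises $\lambda(\X)$ along the strict transform of $\pr^1\times\{0\}$. Hence $\lambda(\X).C=\deg\lambda(X_0)$, and \eqref{eq:degree} gives $\theta(d)/a_0=8/9$.

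By Riemann--Roch on the compactification of $S$, twisting by $-cC$ changes $w(j,k)$ by
$$-ck\,d(k)-\tfrac12h(k)(c^2k^2+ck).$$
By \eqref{eq:expansion}, it changes $\beta(k)$ by
$$\frac{c\,d(k)}{kh(k)}+\frac{c^2}2+\frac c{2k}.$$
The coefficient of $k^{-1}$ in this expression is $c\big(\frac12-\theta(d)/a_0\big)=-\frac7{18}c$. Thus $\W_1<0$ for large $c$, and $X_0$ is not semistable.
\end{proof}

\end{document}
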